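\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\ot}{\otimes}
\newcommand{\IH}{\operatorname{IH}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}

\begin{document}

\title[Fomin--Kirillov algebras and Nichols algebras]
{Fomin--Kirillov algebras of large rank are not Nichols algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the conjecture that the Fomin--Kirillov algebra $\E_n$
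is the Nichols algebra $\B_n$ of the transpositions of the symmetric
group $S_n$. In fact, for every $n\ge 11$ the algebra $\B_n$ is not
finitely presented: it needs a new relation in each odd degree
$m\ge 39$. The relation of degree $39$ comes from a holomorphic form
on the moduli space of $10$-pointed curves of genus $10$. The others
are obtained from a monotonicity theorem for the numbers of relations,
valid for all $n\ge 7$. As applications, we treat the Nichols algebras
of the classical Weyl groups, and the Hopf algebra generated by the
vertices and arrows of the Hopf quiver of transpositions.
\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

\subsection{}
Gabriel's description of an algebra has two ingredients, a quiver and
an ideal of relations. For coalgebras the first ingredient is well
understood. Chin and Montgomery [CMon] embedded every pointed coalgebra
in a path coalgebra. Chen, Huang and Zhang [CHZ] compared the different
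definitions of the quiver, and extended the embedding to all coalgebras
with separable coradical.

For Hopf algebras the second ingredient is a central difficulty. The
quivers whose path coalgebras carry graded Hopf structures were found
by Cibils and Rosso [CR]. Such a structure is given by a Yetter--Drinfeld
module $V$ over a group $G$. Its smallest Hopf subalgebra with the same
quiver is the bialgebra of type one $\B(V)\#\C G$ of Nichols [Nic],
where $\B(V)$ is the Nichols algebra. One therefore asks for the
defining relations of $\B(V)$; see [AS]. They are known for the
finite-dimensional Nichols algebras over abelian groups by the work of
Angiono [A], and for several families over non-abelian groups; see for
instance [GHV], [ALS] and [AG].

\subsection{}
The best known open case is that of the transpositions. Let $V_n$ be the
vector space spanned by symbols $x_{ij}=-x_{ji}$, where
$1\le i\ne j\le n$. It is a Yetter--Drinfeld module over $S_n$, with
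$\deg x_{ij}=(i\,j)$ and $\sigma\cdot x_{ij}=x_{\sigma(i)\sigma(j)}$.
Put $\B_n=\B(V_n)$.

In their work on Schubert calculus, Fomin and Kirillov [FK] introduced
the algebra $\E_n$ generated by $V_n$ with the relations
\begin{equation}\label{FK}
x_{ij}^2=0,\qquad x_{ij}x_{kl}=x_{kl}x_{ij},\qquad
x_{ij}x_{jk}+x_{jk}x_{ki}+x_{ki}x_{ij}=0,
\end{equation}
where $i,j,k,l$ are distinct. These are the quadratic relations of
$\B_n$, so there is a surjection of braided Hopf algebras
$\E_n\to\B_n$. It is bijective for $n\le4$ by Milinski and Schneider
[MS], and for $n=5$ by a computation of Gra\~na (see [GHV]). It has
been conjectured to be bijective for all $n$; see [MS], Majid [Maj]
and Bazlov [Baz]. The problem is also recalled in the introduction
of [HV].

A geometric approach has been available for some years. Ellenberg,
Tran and Westerland [ETW] related quantum shuffle algebras to the
homology of Hurwitz spaces. Kapranov and Schechtman [KS1, KS2] showed
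that Nichols algebras correspond to intersection complexes on the
symmetric powers of $\C$. Truncations of their correspondence were
studied by Carnovale, Esposito and Rubio y Degrassi [CER]. To our
knowledge, no relation of any $\B_n$ beyond the consequences of
\eqref{FK} has been shown to exist in characteristic zero.

\subsection{}
We prove that the conjecture is false, and that it cannot be repaired
by adding finitely many relations.

\begin{thm}\label{main}
Let $n\ge 11$. Every minimal system of homogeneous relations of $\B_n$
contains a relation of degree $m$, for each odd $m\ge39$. In particular,
$\E_n\to\B_n$ is not injective, and $\B_n$ is not finitely presented.
\end{thm}

In Section 2 we use [KS1] to identify the minimal relations of degree
$m$ with the primitive middle intersection cohomology of a projective
variety $Y_m$ of dimension $m-2$. This variety compactifies the space
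of covers of degree $n$ of the affine line with $m$ simple branch
points, modulo affine transformations. In particular, a holomorphic
form of top degree on $Y_m$ gives a relation.

In Section 3 we find such a form for $n=11$ and $m=39$ (Theorem
\ref{seed}). A component of $Y_{39}$ is generically finite over the
moduli space of $10$-pointed curves of genus $10$, and that space
carries a form because of the divisor of curves on K3 surfaces.

In Section 4 we define two operators by adding a node to a cover, and
show that their commutator is given by the number $n(n-1)-(n-6)m$
(Theorem \ref{comm}). In Section 5 we combine this with the
Hodge--Riemann relations. Whenever the number is negative, $\B_n$ has
at least as many minimal relations in degree $m+2$ as in degree $m$
(Theorem \ref{mono}). Theorem \ref{main} follows. Section 6 contains
the applications.

The proof does not write down the new relations, and it leaves the
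conjecture undecided for $6\le n\le10$.

\subsection{}
The ground field is $\C$ unless stated otherwise. Let $V$ be a
finite-dimensional Yetter--Drinfeld module over a finite group, with
braiding $c(v\ot w)=g\cdot w\ot v$ for $v$ of degree $g$. For $w\in S_m$
let $c_w$ be the action on $V^{\ot m}$ of the reduced positive braid
lifting $w$, and put $\mathfrak S_m=\sum_w c_w$. Then
$$\B(V)=T(V)/\mathcal J,\qquad \mathcal J_m=\Ker\mathfrak S_m;$$
see [AS]. The number of elements of degree $m$ in any minimal system of
homogeneous relations is
$$r_m(V)=\dim\frac{\mathcal J_m}{V\ot\mathcal J_{m-1}+\mathcal J_{m-1}\ot V}
=\dim\Tor_2^{\B(V)}(\C,\C)_m .$$
Thus $\B(V)$ is finitely presented if and only if $r_m(V)=0$ for all
large $m$.

\subsection{}
Intersection complexes are normalized so that they restrict to the
given local system in degree $0$. On a stratum of codimension $b>0$
their stalks then lie in degrees less than $b$. We use the decomposition
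theorem, the hard Lefschetz theorem and the Hodge--Riemann relations
for intersection cohomology, and the formalism of mixed Hodge modules
([BBD], [S1], [S2], [dCM]). All local systems whose intersection
complexes we take have finite monodromy.

Let $Z_m\simeq\C^m$ be the space of effective divisors of degree $m$ on
$\C$, or of monic polynomials. It is stratified by multiplicities. The
open stratum $Z_m^\circ$ has the braid group as fundamental group. Let
$\cL_m(V)$ be the local system on $Z_m^\circ$ with fibre $V^{\ot m}$, on
which the $i$-th standard generator acts by $-c$ in the positions
$i,i+1$.

\begin{thm}[Kapranov--Schechtman {[KS1, \S3.3]}]\label{KS}
The space $\Tor_j^{\B(V)}(\C,\C)_m$ is isomorphic to the cohomology in
degree $m-j$ of the stalk of $\IC(Z_m,\cL_m(V))$ at the origin.
\end{thm}

With this sign, the exterior algebra on one generator corresponds to
the constant sheaves; compare the example of degree two in [KS2, \S1].

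\section{Relations and Hurwitz spaces}

\subsection{}
Fix $n$, let $\cT$ be the set of transpositions of $S_n$, and put
$\cL_m=\cL_m(V_n)$. The braid group acts on $\cT^m$ by the Hurwitz moves
$$(\dots,\tau,\tau',\dots)\longmapsto(\dots,\tau\tau'\tau,\tau,\dots).$$
The next lemma is a form of the twist equivalence of Vendramin [V].

\begin{lem}\label{perm}
The local system $\cL_m$ is given by the permutation representation
on $\cT^m$.
\end{lem}

\begin{proof}
Let $\epsilon_1,\dots,\epsilon_n$ be anticommuting generators of a
Clifford algebra, with $\epsilon_i^2=1$, and put
$u_{ij}=(\epsilon_i-\epsilon_j)/\sqrt2$. These elements generate a
central extension of $S_n$ by $\{\pm1\}$, and
$$u_{ij}u_{kl}=-u_{\tau(k)\tau(l)}u_{ij},\qquad
-c(x_{ij}\ot x_{kl})=-x_{\tau(k)\tau(l)}\ot x_{ij},$$
where $\tau=(i\,j)$. Choose a lift $\tilde\sigma$ of each
$\sigma\in S_n$. For a tuple $((i_1\,j_1),\dots,(i_m\,j_m))$ with
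product $\sigma$, write $u_{i_1j_1}\cdots u_{i_mj_m}=\eta\tilde\sigma$
with $\eta=\pm1$. The tensor
$\eta\, x_{i_1j_1}\ot\cdots\ot x_{i_mj_m}$ depends only on the tuple.
These tensors form a basis of $V_n^{\ot m}$, and the two formulas show
that $-c$ permutes them by the Hurwitz moves.
\end{proof}

\subsection{}
Let $X_m^\circ\to Z_m^\circ$ be the covering with fibre $\cT^m$. A point
of $X_m^\circ$ is a cover of $\C$ of degree $n$, possibly disconnected,
with $m$ simple branch points and with its sheets numbered far out on
the positive real axis. The product of the tuple is the monodromy at
infinity. Let $X_m\to Z_m$ be the normalization of $Z_m$ in
$X_m^\circ$. Since this map is finite, the complex
$$I_m=\IC(Z_m,\cL_m)$$
is the direct image of the intersection complex of $X_m$.

A full rotation of $\C$ conjugates a tuple by its product. Hence the
action of $T=\C^\times$ on $\C$ through the $n!$-th power lifts to all
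the $X_m$. We measure weights so that the coordinate of $\C$ has weight
$1$. We write $H_T^*(\mathrm{pt})=\C[\hbar]$, where the divisor of a
function of weight $w$ has class $w\hbar$.

Let $m\ge2$. Translation gives $X_m=\C\times X'_m$, where $X'_m$ lies
over the divisors with sum zero. Each connected component of $X'_m$ is
a cone. Let $Y_m$ be the quotient by $T$ of the complement of the
vertices. It is a projective variety of dimension $m-2$, finite over
the weighted projective space $\mathbb P(2,\dots,m)$. On $Y_m$ the class
$\hbar$ is a positive multiple of an ample class.

The aim of this section is the following criterion.

\begin{thm}\label{crit}
The number $r_m(V_n)$ is the dimension of the primitive part of
$\IH^{m-2}(Y_m)$. It is positive if a smooth projective model of some
component of $Y_m$ has a nonzero holomorphic form of degree $m-2$.
\end{thm}

\subsection{}\label{equiv}
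We first collect the properties of the equivariant intersection
cohomology
$$M_m=H_T^*(Z_m,I_m)=\IH_T^*(X_m).$$
Here and below, equivariant sheaves and Hodge modules on a $T$-variety
$Z$ are understood on $(Z\times(\C^k\setminus0))/T$ for large $k$. The
following description of a cone is the usual consequence of hard
Lefschetz; see [BL, \S14].

\begin{itemize}
\item[(a)] $M_m$ is a free $\C[\hbar]$-module, and $M_m/\hbar M_m$ is
the cohomology of the stalk of $I_m$ at the origin. It vanishes in
degrees greater than $m-2$.
\item[(b)] For $k\le m-2$, restriction is an isomorphism of Hodge
structures $M_m^k\simeq\IH^k(Y_m)$.
\end{itemize}

The standard scalar product on the permutation representation extends,
by Verdier duality, to a pairing $I_m\ot I_m\to\C_{Z_m}$. Taking
cohomology and dividing by $m!$, we obtain a graded symmetric
$\C[\hbar]$-bilinear form
$$\langle\ ,\ \rangle:M_m\times M_m\longrightarrow
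H_T^*(Z_m)=\C[\hbar],$$
which preserves degrees. Suppose $\deg u+\deg v=2l\le2(m-2)$. Restricting
the pairing to $\mathbb P(2,\dots,m)$, we see that on each component
$\langle u,v\rangle/\hbar^l$ is a positive constant times the
intersection number $\int_{Y_m}\hbar^{m-2-l}uv$. It follows that for
$k\le m-2$ the space
$$P_m^k=\{u\in M_m^k\ |\ \langle u,M_m^{k-2}\rangle=0\}$$
is the primitive part of $\IH^k(Y_m)$. In particular,
$M_m^k=P_m^k\oplus\hbar M_m^{k-2}$. The Hodge--Riemann relations say
that for nonzero $u\in P_m^k$ of type $(p,q)$ we have
\begin{equation}\label{HR}
i^{p-q}(-1)^{k(k-1)/2}\,\langle u,\bar u\rangle\in\mathbb R_{>0}\,\hbar^k .
\end{equation}

\subsection{Proof of Theorem \ref{crit}}
By Theorem \ref{KS} and (a) we have
\begin{equation}\label{rm}
r_m(V_n)=\dim M_m^{m-2}/\hbar M_m^{m-4}=\dim P_m^{m-2}.
\end{equation}
This is the first assertion. Put $d=m-2$, and let $\widetilde Y\to Y_m$
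be a resolution. The decomposition theorem gives a decomposition of
Hodge structures
$$H^d(\widetilde Y)=\IH^d(Y_m)\oplus H',$$
where $H'$ restricts to zero on a dense open subset. A nonzero
holomorphic form has nonzero cohomology class on every dense Zariski
open subset [D, \S3.2]. Its component in $\IH^d(Y_m)$ is therefore a
nonzero class of type $(d,0)$. Such a class is not divisible by
$\hbar$, which has type $(1,1)$. \hfill$\square$

\section{A relation of degree 39}

\subsection{}
In this section $n=11$. We prove

\begin{thm}\label{seed}
We have $r_{39}(V_{11})>0$.
\end{thm}

\subsection{}
Let $\Mbar_{g,k}$ be the smooth proper stack of stable $k$-pointed
curves of genus $g$. Let $\lambda$ be the determinant of the Hodge
bundle, $\psi_i$ the cotangent line at the $i$-th point, and $\delta$
the total boundary divisor. We need two known results. First, the
canonical bundle of the stack is
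\begin{equation}\label{can}
13\lambda+\psi_1+\cdots+\psi_k-2\delta;
\end{equation}
see [ACG, Chapter XIII, \S7]. Second, Farkas and Popa [FP] proved that
the closure in $\Mbar_{10}$ of the locus of curves lying on a K3 surface
is a divisor of class
\begin{equation}\label{K3}
7\lambda-\delta_0-5\delta_1-9\delta_2-12\delta_3-14\delta_4-b_5\delta_5,
\qquad b_5\ge6 .
\end{equation}

The canonical divisor in the next lemma is known from the study of
Kodaira dimensions by Farkas and Verra [FV] and by Barros and Mullane
[BM]. We give the argument because we need a section of the canonical
bundle itself, rather than of one of its powers.

\begin{lem}\label{form}
There is a nonzero holomorphic form of degree $37$ on $\Mbar_{10,10}$.
\end{lem}

\begin{proof}
The Picard group of the stack $\Mbar_{10}$ is torsion free [AC]. Hence
\eqref{K3} gives a nonzero section of $7\lambda$ which vanishes on the
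whole boundary. Let $\chi$ be its pullback to $\Mbar_{10,10}$.
Evaluation of differentials at the ten marked points maps the Hodge
bundle to the direct sum of the cotangent lines. Its determinant
$\vartheta$ is a nonzero section of $-\lambda+\sum\psi_i$; compare [L].
Thus $\chi^2\vartheta$ is a nonzero section of $13\lambda+\sum\psi_i$.

Consider a component of the boundary of $\Mbar_{10,10}$. If it lies over
the boundary of $\Mbar_{10}$, then $\chi^2$ vanishes on it to order at
least $2$. Otherwise its general curve has a rational tail containing
at least two marked points. Every section of the dualizing sheaf
vanishes on that tail. So two rows of the evaluation matrix vanish on
the component, and $\vartheta$ vanishes on it to order at least $2$. By
\eqref{can}, $\chi^2\vartheta$ defines a section of the canonical
bundle. Finally, $\dim\Mbar_{10,10}=37$.
\end{proof}

\begin{lem}\label{dominant}
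Some component of $Y_{39}$ has a dominant rational map to
$\Mbar_{10,10}$.
\end{lem}

\begin{proof}
Let $X\subseteq X_{39}^\circ$ consist of the connected covers whose
monodromy at infinity is $(10\ 11)$. It is a union of components. Such
a cover is a meromorphic function of degree $11$ on a compact curve
$C$. It has simple poles $p_1,\dots,p_9$, ordered by the numbering of
the sheets, and a double pole $p_{10}$. The Riemann--Hurwitz formula
gives $2g-2=-22+39+1$, so $C$ has genus $10$. We obtain a morphism
$X\to\mathcal M_{10,10}$ which is invariant under translations and
under $T$. It suffices to show that it is dominant.

Let $(C,p_1,\dots,p_{10})$ be general, and put
$A=p_1+\cdots+p_9+2p_{10}$. Each divisor $A-p_j$ imposes ten independent
conditions on holomorphic differentials. Therefore $h^0(A-p_j)=1$ for
all $j$, and $h^0(A)=2$. Hence there is a function on $C$ whose polar
divisor is exactly $A$. Its total ramification over $\C$ is $39$.

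Suppose it has $k$ distinct branch points in $\C$. A cover of given
degree is determined by its branch points up to finitely many choices,
and affine transformations do not change the pointed curve. So the
pointed curves obtained in this way depend on at most $\max(k-2,0)$
parameters. For a general pointed curve this forces $k\ge39$. Thus
there are exactly $39$ branch points, all simple, and a suitable
numbering of the sheets gives a point of $X$.
\end{proof}

\subsection{Proof of Theorem \ref{seed}}
Let $\widetilde Y$ be a smooth projective model of the component in
Lemma \ref{dominant}. It has dimension $37$, so its rational map to
$\Mbar_{10,10}$ is generically finite. The form of Lemma \ref{form} is
square integrable. Its pullback is thus a nonzero square integrable
rational form of top degree on $\widetilde Y$, and such a form has no
poles. Now apply Theorem \ref{crit}. \hfill$\square$

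\section{Adding a node}

\subsection{}\label{ops}
Let $n$ be arbitrary again. We construct operators between $M_m$ and
$M_{m+2}$. The construction is modelled on the operators of Nakajima
[Nak] on Hilbert schemes of surfaces, and on their analogues for curves
due to Rennemo [R].

Put $W=\C\times Z_m$, and let $J$ be the pullback of $I_m$ to $W$. Then
$H_T^*(W,J)=M_m$. The map
$$a:W\longrightarrow Z_{m+2},\qquad (t,D)\longmapsto D+2t,$$
is finite, and birational onto the discriminant. Let $W^\circ$ be the
open set where $D$ is reduced and $t\notin D$. Over $W^\circ$, a local
section of $a^*I_{m+2}$ is a function $\phi$ on $\cT^{m+2}$ which is
invariant under the last Hurwitz move. We send it to the section
\begin{equation}\label{rho}
(\tau_1,\dots,\tau_m)\longmapsto
\sum_{\tau\in\cT}\phi(\tau_1,\dots,\tau_m,\tau,\tau)
\end{equation}
of $J$. This does not depend on the choice of paths. Indeed, the sum
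runs over all ways of gluing two points of the given cover above $t$ to
a node, and smoothing that node.

\begin{lem}\label{extend}
The map \eqref{rho} extends uniquely to a morphism
$\rho:I_{m+2}\to a_*J$. It is $T$-equivariant, and underlies a morphism
of complexes of mixed Hodge modules.
\end{lem}

\begin{proof}
Let $\iota$ be the inclusion of the discriminant. Then
$\iota^*I_{m+2}[m+1]$ is a mixed Hodge module of weights at most $m+1$.
Its quotient of weight $m+1$ is semisimple, and agrees with it on the
open stratum of the discriminant. It therefore maps canonically onto
the intersection complex of its restriction to that stratum. Since $a$
is finite, $a_*J$ is also an intersection complex on the discriminant.
So \eqref{rho} extends. All these steps are equivariant. The extension
is unique because $a_*J[m+1]$ has no nonzero perverse subobject with
smaller support.
\end{proof}

Let $\gamma:a_*J\to I_{m+2}[2]$ be the Verdier dual of $\rho$. On
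cohomology, $\gamma$ and $\rho$ give $\C[\hbar]$-linear maps
$$e:M_m^k\longrightarrow M_{m+2}^{k+2},\qquad
f:M_{m+2}^k\longrightarrow M_m^k.$$
They are defined over $\mathbb Q$, and have Hodge types $(1,1)$ and
$(0,0)$. The Gysin map $H_T^*(W)\to H_T^{*+2}(Z_{m+2})$ is
multiplication by the class $(m+2)(m+1)\hbar$ of the discriminant.
Since our pairing on $M_m$ was divided by $m!$, duality gives
\begin{equation}\label{adj}
\langle eu,v\rangle=\hbar\,\langle u,fv\rangle
\qquad(u\in M_m,\ v\in M_{m+2}).
\end{equation}

The rest of this section is devoted to the following formula.

\begin{thm}\label{comm}
For $m\ge2$ we have
$$fe-ef=\bigl(n(n-1)-(n-6)m\bigr)\,\hbar\qquad\text{on }M_m.$$
\end{thm}

We prove it for morphisms of complexes. Lemma \ref{bound} allows us to
discard the most singular strata, and Lemma \ref{diag} is the
computation on what remains.

\subsection{}
Stratify $W$ by the connected components of the preimages of the strata
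of $Z_{m+2}$. Let $i:S\to W$ be a stratum, let $(t,D)\in S$, and suppose
that $D+2t$ has $s$ multiple points. For such a point $z$, of
multiplicity $\mu\ge2$, put
$$d(z)=s-1+\min(\mu-2,\,2),$$
and let $J(z)$ be the stalk of $J$ at $(z,D+2t-2z)$. The stalk of
$a^*a_*J$ at $(t,D)$ is the direct sum of all the $J(z)$.

\begin{lem}\label{bound}
Let $b$ be the codimension of $S$. Then $J(z)$ lies in degrees at most
$b-d(z)$, and $i^!J$ lies in degrees at least $b+d(t)$.
\end{lem}

\begin{proof}
Near a divisor with multiplicities $\mu_1,\mu_2,\dots$, the space $Z_m$
is a product of the $Z_{\mu_j}$. There $\cL_m$ is a direct sum of
external products of local systems, since its monodromy is finite. An
intersection complex with full support on $Z_\mu$ has its stalk at the
origin in degrees at most $\max(\mu-2,0)$. By the K\"unneth formula,
the stalk of $I_m$ lies in degrees at most $\sum_j\max(\mu_j-2,0)$.

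For the divisor $D+2t$ this sum equals $b+1-s$. Subtracting $2z$ lowers
it by $\min(\mu-2,2)$, where $\mu$ is the multiplicity of $z$. This
proves the first assertion. The second follows from the first, with
$z=t$, by the self-duality of $J$.
\end{proof}

We use the lemma as follows. Let $F$ be an equivariant complex,
constructible for our stratification, on an open union of strata in
which $S$ is closed. Suppose its stalks on $S$ are sums of complexes
$J(z)$ with
\begin{equation}\label{three}
d(z)+d(t)\ge3 .
\end{equation}
Then $\Hom(i^*F,i^!J[2])=0$. Hence a morphism $F\to J[2]$ is determined
by its restriction to the complement of $S$. We say that $S$ can be
\emph{discarded}.

\subsection{}
Let $\Omega\subseteq W$ be the open set where $t\notin D$ or $D$ is
reduced. The fibre product $W\times_{Z_{m+2}}W$ is the union of the
diagonal and of the image of $W'=\C^2\times Z_{m-2}$ under the pair of
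maps
$$q_1(t,t',D')=(t,D'+2t'),\qquad q_2(t,t',D')=(t',D'+2t).$$
These two parts meet only over points $(t,D)$ at which $t$ is a
multiple point of $D$. Consequently
\begin{equation}\label{split}
a^*a_*J|_\Omega=J|_\Omega\oplus J',
\end{equation}
where the stalk of $J'$ is the sum of the $J(z)$ with $z\ne t$. By
adjunction, a morphism $a_*J\to a_*J[2]$ thus has a \emph{diagonal}
component $J|_\Omega\to J|_\Omega[2]$ and an \emph{off-diagonal}
component $J'\to J|_\Omega[2]$.

\begin{lem}\label{diag}
The diagonal component of $\rho\gamma$ is multiplication by
$(n(n-1)-(n-6)m)\hbar$.
\end{lem}

\begin{proof}
Consider the covering of $W^\circ$ whose points over $(t,D)$ are the
points of $X_m$ over $D$, each with an unordered pair of sheets over
$t$. Let $\Gamma$ be the normalization of $\Omega$ in this covering.
There are maps
$$\pi:\Gamma\longrightarrow(\C\times X_m)|_\Omega,\qquad
\nu:\Gamma\longrightarrow X_{m+2}.$$
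The first forgets the pair and is finite of degree $\binom n2$. The
second glues the pair to a node. We describe $\nu$ locally. Write
$t_1,t_2$ for the two branch points which merge at $t$, and put
$\xi=(t_1-t_2)^2$.

Where $t\notin D$, the space $X_{m+2}$ is locally $X_m\times X_2$. The
component of $X_2$ belonging to $(\tau,\tau)$ is a copy of $Z_2$. So
$\pi$ is \'etale, and $X_{m+2}$ is locally the product of $\Gamma$ with
a disc having coordinate $\xi$.

The rest of $\Omega$ is the smooth divisor $\Sigma$ where $t$ equals a
point $x$ of the reduced divisor $D$. There $X_{m+2}$ is locally
$X_{m-1}^\circ\times X_3$, and the relevant components of $X_3$ are
those of the triples $(\tau,\tau',\tau')$. Here $\tau$ is the monodromy
at $x$ and $\tau'$ is the chosen pair. In each case we shall see that
the component is smooth, and that $\nu$ is locally a homeomorphism onto
a hypersurface. Let $\zeta$ be a reduced equation of that hypersurface.
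We compute the meromorphic function $\zeta/\xi$ on $\Gamma$.

(i) \emph{$\tau'$ is disjoint from $\tau$.} The component is
$Z_1\times Z_2$, and we may take $\zeta=\xi$.

(ii) \emph{$\tau'=\tau$.} The component is $Z_3$, the map $\pi$ is
\'etale, and $\zeta$ is the discriminant of the cubic with roots
$t_1,t_2,x$. Thus $\zeta/\xi=(t-x)^4$.

(iii) \emph{$\tau$ and $\tau'$ generate a group $S_3$.} There are $n-2$
such groups for a given $\tau$. On its three connected sheets the cover
has genus $0$, with a double and a simple pole. It can be written
uniquely as
$$u\longmapsto u^2+\alpha u+\beta u^{-1}+\kappa,$$
the sign of $u$ being fixed by the numbering of the sheets. The critical
values are $3u^2+2\alpha u+\kappa$, where $2u^3+\alpha u^2=\beta$. They
define a weighted homogeneous polynomial map $\C^3\to Z_3$. They all
coincide only if $\alpha=\beta=0$. Indeed, for $\beta\ne0$ one fibre of
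a cover of degree $3$ cannot carry total ramification $3$, and for
$\beta=0$ they are $\kappa,\kappa,\kappa-\alpha^2/4$. The map is
therefore finite, and the component is $\C^3$.

In this component $\Gamma$ is the hyperplane $\beta=0$, on which
$t-x=\alpha^2/4$. For $\alpha\ne0$ and small $\beta$, the merging
critical values are $\kappa\pm2\sqrt{\alpha\beta}+O(\beta)$. With
$\zeta=\beta$ we get $\zeta/\xi=1/(16\alpha)$.

\smallskip
These descriptions show that $\nu^*\IC(X_{m+2})=\IC(\Gamma)$, and that
$\nu$ is everywhere locally a homeomorphism onto a Cartier divisor.
The line bundles of these local divisors pull back to an equivariant
line bundle $\cN$ on $\Gamma$. The Gysin map of $\nu$, followed by
restriction to the same local branch, is multiplication by $c_1(\cN)$.
Over $\Omega$ the morphism $\rho$ is restriction along $\nu$ followed by
the trace $\pi_*$, since both are determined by their values on
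$W^\circ$. Dually, $\gamma$ is $\pi^*$ followed by the Gysin map. So the
diagonal component of $\rho\gamma$ is $\pi_*\,c_1(\cN)\,\pi^*$.

The function $\xi$ has weight $2$, and trivializes $\cN^{-1}$ away from
$\Sigma$. Therefore $c_1(\cN)=2\hbar+[R]$, where $R$ is the divisor over
$\Sigma$ given locally by $\zeta/\xi$. The term $2\hbar$ contributes
$2\binom n2\hbar=n(n-1)\hbar$. Near $\Sigma$ the source and target of
$\pi$ are smooth, so the second term contributes multiplication by the
divisor $\pi_*R$. By (i), (ii) and (iii) this is the pullback of
$$\bigl(4-(n-2)\bigr)\Sigma=(6-n)\Sigma .$$
Finally, $\Sigma$ is the zero locus of the value at $t$ of the monic
polynomial with divisor $D$. This function has weight $m$, so
$[\Sigma]=m\hbar$.
\end{proof}

\subsection{Proof of Theorem \ref{comm}}
Let $K$ be the pullback of $I_{m-2}$ to $W'$. The morphisms $\rho$ and
$\gamma$ for $m-2$ give morphisms $J\to q_{2*}K$ and
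$q_{1*}K\to J[2]$. Since $aq_1=aq_2$, we can form the composite
$$\theta:\ a_*J\longrightarrow a_*q_{2*}K=a_*q_{1*}K\longrightarrow a_*J[2].$$
On cohomology $\theta$ induces $ef$, while $\rho\gamma$ induces $fe$. We
show that
$$\Phi=\rho\gamma-\theta-\bigl(n(n-1)-(n-6)m\bigr)\hbar$$
is zero, regarding it as a morphism $a^*a_*J\to J[2]$.

Consider a stratum outside $\Omega$. There $t$ has multiplicity at least
$3$ in $D+2t$, and at least $4$ if $s=1$. Hence $d(t)\ge2$, and
$d(z)\ge1$ for every multiple point $z$. So \eqref{three} holds. We
discard these strata in order of increasing dimension, and are left
with the two components of $\Phi$ given by \eqref{split}.

The morphism $\theta$ factors through restriction to the part $W'$ of
the fibre product, so its diagonal component is zero. By Lemma
\ref{diag}, the diagonal component of $\Phi$ is zero.

The off-diagonal component of $\Phi$ is that of $\rho\gamma-\theta$. On
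the support of $J'$ we have $s\ge2$. So \eqref{three} holds there except
on the stratum $S$ where $D+2t$ has two double points $t,t'$ and no
other multiple point. We discard the other strata of the support. On
$S$ the complex $J'$ is a local system in degree $0$, and $i^!J$ is a
local system in degree $2$. The two morphisms to be compared are now
maps of local systems on $S$, and we may compare them locally.

Near a point of $S$ we have $X_{m+2}=X_{m-2}^\circ\times X_2\times X_2$,
where the last two factors belong to $t$ and $t'$. Both morphisms
consist of the restriction \eqref{rho} in the factor belonging to $t$
and its dual Gysin map in the factor belonging to $t'$. They differ
only in the order of these two operations. Operations on different
factors commute, and so $\Phi=0$. \hfill$\square$

\begin{rem}
For $n=2$ we have $X_m=Z_m$ and $M_m=\C[\hbar]$. On $M_m$ the map $f$ is
the identity and $e$ is multiplication by $(m+2)(m+1)\hbar$. The theorem
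then reads $(m+2)(m+1)-m(m-1)=2+4m$.
\end{rem}

\section{Infinitely many relations}

\subsection{}
Once the commutator is negative, every relation produces another one.

\begin{thm}\label{mono}
Let $n\ge7$ and $m>n(n-1)/(n-6)$. Then
$$r_{m+2}(V_n)\ge r_m(V_n).$$
\end{thm}

\begin{proof}
Put $h=n(n-1)-(n-6)m$. Then $h<0$ and $m\ge4$. By \eqref{rm} it
suffices to prove that the map
$$P_m^{m-2}\longrightarrow M_{m+2}^m/\hbar M_{m+2}^{m-2}$$
induced by $e$ is injective. Its kernel is a Hodge substructure.
Suppose it contains a nonzero element $v$ of type $(p,q)$. Then
$$ev=\hbar y,\qquad y\in M_{m+2}^{m-2},$$
and $y$ has type $(p,q)$. By (a) of \ref{equiv} we have
$M_{m-2}^{m-2}=\hbar M_{m-2}^{m-4}$. So we may also write
$$fv=\hbar w,\qquad w\in M_{m-2}^{m-4},$$
where $w$ has type $(p-1,q-1)$.

Both $y$ and $w$ are primitive. Indeed, $v$ is orthogonal to
$M_m^{m-4}$, and so \eqref{adj} gives
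\begin{align*}
\langle y,x\rangle&=\langle v,fx\rangle=0
&&\text{for }x\in M_{m+2}^{m-4},\\
\hbar^2\langle x,w\rangle&=\langle ex,v\rangle=0
&&\text{for }x\in M_{m-2}^{m-6}.
\end{align*}
Next, \eqref{adj} and Theorem \ref{comm} yield
$$\langle ev,e\bar v\rangle=\hbar\langle v,fe\bar v\rangle
=h\hbar^2\langle v,\bar v\rangle+\hbar^2\langle fv,f\bar v\rangle,$$
that is,
$$\langle y,\bar y\rangle
=h\langle v,\bar v\rangle+\hbar^2\langle w,\bar w\rangle .$$
Multiply this equation by $i^{p-q}(-1)^{(m-2)(m-3)/2}\hbar^{2-m}$ and
apply \eqref{HR}. The elements $y$ and $v$ are primitive of degree
$m-2$. So the left side becomes nonnegative, and the first term on the
right becomes negative. The element $w$ is primitive of degree $m-4$,
where the sign in \eqref{HR} is the opposite one. So the last term
becomes nonpositive. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}
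For $n=11$ the bound in Theorem \ref{mono} is $m>22$. Together with
Theorem \ref{seed}, this gives
$$0<r_{39}(V_{11})\le r_{41}(V_{11})\le r_{43}(V_{11})\le\cdots.$$
For $n\ge11$ the space $V_{11}$ is a braided subspace of $V_n$. As the
monodromy is finite, $\cL_m(V_{11})$ is a direct summand of
$\cL_m(V_n)$. Hence $r_m(V_n)\ge r_m(V_{11})$ by Theorem \ref{KS}.
\hfill$\square$

\begin{rem}
For $n=7,8,9,10$, Theorem \ref{mono} gives an alternative. Either $\B_n$
is defined by relations of degree at most $42$, $28$, $24$, $22$
respectively, or it is not finitely presented.
\end{rem}

\section{Applications}

\subsection{}
We begin with the Fomin--Kirillov algebras themselves.

\begin{cor}
Let $n\ge11$.
\begin{itemize}
\item[(i)] Over every field, $\E_n$ has a nonzero primitive element
whose degree lies between $2$ and $39$. In particular, $\E_n$ is not
the Nichols algebra of $V_n$.
\item[(ii)] Over a field of characteristic zero, $\E_n$ has an infinite
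strictly ascending chain of Hopf ideals. Neither $\E_n$ nor $\B_n$ is
left or right noetherian.
\end{itemize}
\end{cor}

\begin{proof}
The relations \eqref{FK} and the operators $\mathfrak S_m$ have integer
coefficients. So the numbers $r_m(V_n)$ are the same for all fields of
characteristic zero. Reduction modulo a prime cannot decrease
$\dim(\E_n)_{39}$, and cannot increase
$\dim(\B_n)_{39}=\operatorname{rank}\mathfrak S_{39}$. Thus over every
field the kernel of $\E_n\to\B_n$ is nonzero in degree $39$. Its nonzero
elements of least degree are primitive. This proves (i).

The ideal of $T(V_n)$ generated by $\mathcal J_2,\dots,\mathcal J_m$ is
a Hopf ideal, because $\mathcal J$ is a graded coideal. By Theorem
\ref{main}, the images of these ideals in $\E_n$ do not stabilize.
Finally, a connected graded algebra which is noetherian on one side has
finite-dimensional $\Tor_2$. So $\B_n$ is not noetherian on either
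side, and neither is $\E_n$.
\end{proof}

\subsection{}
Bazlov [Baz] attached a Nichols algebra $\B_G$ to every finite Coxeter
group $G$. It is generated by symbols $x_\alpha=-x_{-\alpha}$ indexed by
the roots. The degree of $x_\alpha$ is the reflection in $\alpha$, and
$g\cdot x_\alpha=x_{g\alpha}$.

\begin{cor}
If $G$ has type $A_{n-1}$, $B_n$ or $D_n$ with $n\ge11$, then $\B_G$ has
a minimal relation in every odd degree $m\ge39$.
\end{cor}

\begin{proof}
A root subsystem of type $A_{10}$ spans a braided subspace isomorphic
to $V_{11}$. Now argue as in \ref{end}.
\end{proof}

\subsection{}
We return to the dual Gabriel theorem. Let $Q$ be the Cayley quiver of
$S_n$ with respect to the transpositions. It is the Gabriel quiver of
the pointed Hopf algebra $H=\B_n\#\C S_n$. The dual Gabriel theorem
realizes $H$ in the path coalgebra $\C Q^c$, as the Hopf subalgebra
generated by the vertices and arrows. The annihilator $H^\perp$ in the
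path algebra $\C Q^a$ is an ideal, the ideal of relations of this
subcoalgebra.

\begin{cor}
Let $n\ge11$. Then $H$ is not finitely presented as an algebra, and the
ideal $H^\perp$ is not finitely generated.
\end{cor}

\begin{proof}
The kernel of $T(V_n)\#\C S_n\to H$ is $\mathcal J\#\C S_n$. If it were
generated in bounded degree, then so would be $\mathcal J$, contrary to
Theorem \ref{main}.

For the second assertion, identify the span of the paths of length $m$
starting at a given vertex with $V_n^{\ot m}$. In this space $H$ is the
image of $\mathfrak S_m$, and $H^\perp$ is the kernel of its transpose.
The braiding is an orthogonal transformation for the basis of paths.
If $w_0$ is the longest element of $S_m$, then
$c_{w_0}=c_{w_0w^{-1}}c_w$ for all $w$. So the transpose is
$$\sum_w c_w^{-1}=c_{w_0}^{-1}\mathfrak S_m,$$
and its kernel is $\mathcal J_m$. Hence a minimal system of homogeneous
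relations between paths which generates $H^\perp$ has $n!\,r_m(V_n)$
elements of length $m$. By Theorem \ref{main} it is infinite.
\end{proof}

\end{document}
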